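\documentclass[a4paper,12pt,reqno]{amsart}
\usepackage{amssymb,amsmath,mathrsfs}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}{Corollary}[section]
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}
\newcommand{\leg}[2]{\Big(\frac{#1}{#2}\Big)}
\newcommand{\LL}{\mathscr{L}}
\newcommand{\XX}{\mathbb{X}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\NN}{\mathcal{N}}
\newcommand{\eps}{\varepsilon}
\newcommand{\sumf}{\sideset{}{^\flat}\sum}
\newcommand{\sums}{\sideset{}{^*}\sum}

\begin{document}

\title{Central values of quadratic Dirichlet $L$-functions over integers with restricted digits}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove unconditionally that $L(\frac12,\chi_d)\neq0$ for a positive proportion of the square-free integers $d$ that avoid a given digit in a sufficiently large base. The same holds in every base for integers with a small positive proportion of their digits prescribed in arbitrary positions. Such families have only $O(X^{1-\delta})$ members of size $X$. Both results follow from an evaluation of the first two mollified moments over sets whose Fourier transform is small in $L^1$ and at rationals of small denominator. We also obtain a power saving in $\sum_d L(\frac12,\chi_d)^2e(d\theta)$, uniformly for $\theta$ on the minor arcs.
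\end{abstract}

\maketitle

\section{Introduction}

In this paper we evaluate mollified moments of quadratic Dirichlet $L$-functions over sparse sets of discriminants, and deduce non-vanishing results for families defined by conditions on digits.

Chowla \cite{Ch} conjectured that $L(\frac12,\chi)\ne0$ for every primitive quadratic character $\chi$. Jutila \cite{Ju} computed the first two moments of these central values, which shows that $\gg X/\log X$ of those with conductor up to $X$ are non-zero. Under the Generalized Riemann Hypothesis, \"Ozl\"uk and Snyder \cite{OS} obtained a non-vanishing proportion of $\frac{15}{16}$. Soundararajan \cite{So} proved unconditionally that $L(\frac12,\chi_{8d})\neq0$ for at least $\frac78$ of the odd square-free $d$, by applying Poisson summation to the mollified second moment. Over function fields, density one results have recently been proved by Koymans, Pagano and Shusterman \cite{KPS} and by Shen \cite{Sh}.

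Such theorems say nothing about a given subfamily of density zero. Baluyot and Pratt \cite{BP} obtained a positive proportion for prime conductors, a family that is thinner by a logarithm. Moments over discriminants in arithmetic progressions were studied by Andrade and Smith \cite{AS}, who showed how the off-diagonal main terms depend on the progression. For complex characters to a single modulus, there are non-vanishing results in thin Galois orbits \cite{KMN} and in thin subgroups \cite{MS}.

Integers with restricted digits form sets that are thinner by a power of $X$ and have no multiplicative structure. Their distribution in residue classes was studied by Erd\H os, Mauduit and S\'ark\"ozy \cite{EMS}, and character sums over them by Banks, Conflitti and Shparlinski \cite{BCS}. Dietmann, Elsholtz and Shparlinski \cite{DES} counted square-free integers with any proportion below $\frac25$ of their binary digits prescribed. Bourgain \cite{Bo} and Swaenepoel \cite{Sw} counted primes with a positive proportion of prescribed digits, and Maynard \cite{Ma1}, \cite{Ma2} found primes with a missing digit. As far as we know, no unconditional positive proportion of non-vanishing was known in any of these families.

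The difficulty lies in the second moment. For discriminants $D$ of size $X$, the value $L(\frac12,\chi_D)^2$ is a Dirichlet polynomial of length $X$. If we average it over a set $\mathcal A$, then even square-root cancellation in every sum $\sum_{D\in\mathcal A}\chi_D(n)$ leaves an error of size $(X/|\mathcal A|)^{1/2}$. So we need cancellation in $n$ as well.

We expand the indicator function of $\mathcal A$ in additive characters $e(D\theta)$ and apply Poisson summation as in \cite{So}. This gives sums of Jacobi symbols $(\frac{k}{m_1m_2})$ with $m_1,m_2\approx X^{1/2}$, in which $k$ is essentially the integer nearest to $\theta m_1m_2$. When $\theta$ is far from rationals of small denominator, we fix $m_1$ and cover the points $(k,m_2)$ by parallel lines. Reciprocity turns the symbol into a Dirichlet character on each line, and the lines are long enough for the Burgess bound. For the remaining $\theta$ there would normally be off-diagonal main terms. We use an approximate functional equation whose weight integrates to zero along every hyperbola $m_1m_2=\text{constant}$, and then these terms vanish.

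Section \ref{results} contains the statements, and Section \ref{prelim} the approximate functional equation and some lemmas. In Section \ref{twisted} we compute the twisted moments, subject to a bound for the dual sum that is proved in Section \ref{dual}. The mollified moments are evaluated in Section \ref{mollified}, and additive twists are treated in Section \ref{additive}. The applications to digits are in Section \ref{digits}.

\section{Statement of results}\label{results}

We write $e(x)=e^{2\pi ix}$ and $\LL=\log X$, and $\|x\|$ is the distance from $x$ to the nearest integer. The primitive character attached to $\mathbb Q(\sqrt d)$ is $\chi_d$. The symbol $\sum^\flat$ denotes a sum over fundamental discriminants, and $\sum^*$ a sum over reduced residues.

Fix a sign $\sigma$ and a positive multiple $B$ of $16$ such that $p^2|B$ for all primes $p|B$. Fix an integer $D_0$ with $D_0\equiv1\pmod 4$ or $D_0\equiv 8,12\pmod{16}$, and with $p^2\nmid D_0$ for all odd $p|B$. Let
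\[
\mathcal D(X)=\{D\equiv D_0\ (\mathrm{mod}\ B):X\le\sigma D\le2X\},\qquad \mathfrak s=\prod_{p\nmid B}(1-p^{-2}).
\]
An element of $\mathcal D(X)$ is a fundamental discriminant if and only if it is not divisible by $p^2$ for any $p\nmid B$. For $w:\mathcal D(X)\to\mathbb C$ put
\[
\NN(w)=X\int_0^1\Big|\sum_Dw(D)e(D\theta)\Big|\,d\theta,\qquad F_w(\theta)=\max_t\Big|\sum_{|D|\le t}w(D)e(D\theta)\Big|.
\]

We use the usual random model for quadratic characters (see \cite{GS}). For $p|B$ let $\XX(p)$ be the Kronecker symbol $(\frac{D_0}p)$. For $p\nmid B$ let the $\XX(p)$ be independent, equal to $0$ with probability $\frac1{p+1}$ and to each of $\pm1$ with probability $\frac p{2(p+1)}$. Extend $\XX$ completely multiplicatively, and let
\[
\mathfrak a_\nu=\prod_p\Big(1-\frac1p\Big)^{\nu(\nu+1)/2}\EE\bigg[\Big(1-\frac{\XX(p)}{\sqrt p}\Big)^{-\nu}\bigg].
\]

\begin{theorem}\label{main}
There is an absolute constant $c>0$ with the following property. Let $\mathcal A\subset\mathcal D(X)$ be non-empty, and suppose that $w=\mathbf 1_{\mathcal A}/|\mathcal A|$ satisfies
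\begin{equation}\label{hyp}
\NN(w)\le X^{1/4000}\qquad\text{and}\qquad\sum_{\substack{1<q\le X^{1/25}\\(q,B)=1}}\frac1{\sqrt q}\ \sums_{a\bmod q}F_w\Big(\frac aq\Big)\le\LL^{-20}.
\end{equation}
Then, as $X\to\infty$ and uniformly in $\mathcal A$, the set $\mathcal A$ contains $(\mathfrak s+o(1))|\mathcal A|$ fundamental discriminants, and
\[
\sumf_{D\in\mathcal A}L(\tfrac12,\chi_D)\sim\frac{\mathfrak s\mathfrak a_1}2|\mathcal A|\log X,\qquad
\sumf_{D\in\mathcal A}L(\tfrac12,\chi_D)^2\sim\frac{\mathfrak s\mathfrak a_2}{24}|\mathcal A|(\log X)^3.
\]
Moreover, $L(\frac12,\chi_D)\ne0$ for a proportion at least $c+o(1)$ of these discriminants.
\end{theorem}

\begin{remark}
The first condition in \eqref{hyp} is used for the characters $(\frac\cdot n)$ of large conductor, and the second for those of small conductor. No equidistribution is required modulo powers of primes dividing $B$, or in subintervals of $[X,2X]$. This matters because sets defined by digits fail to be equidistributed in both respects.
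\end{remark}

Theorem \ref{main} has the following two consequences.

\begin{corollary}\label{missing}
Fix a base $b\ge10^{20000}$, a digit $0\le a<b$ and a sign $\sigma$. Let $\mathcal S(x)$ be the set of square-free integers $1<d\le x$ with no digit $a$ in base $b$. Then
\[
\liminf_{x\to\infty}\frac{|\{d\in\mathcal S(x):L(\frac12,\chi_{\sigma d})\neq0\}|}{|\mathcal S(x)|}\ge c.
\]
\end{corollary}

\begin{corollary}\label{prescribed}
There is an absolute constant $\rho>0$ with the following property. Fix a base $b\ge2$ and a sign $\sigma$. Let $A$ be a non-empty set obtained by prescribing at most $\rho n$ digits of the integers in $[b^n,b^{n+1})$, where the last digit is prescribed and is coprime to $b$. Then $A$ contains $\gg_b|A|$ square-free integers $d$, and $L(\frac12,\chi_{\sigma d})\ne0$ for a proportion at least $c+o(1)$ of them as $n\to\infty$. This is uniform in the positions and values of the prescribed digits.
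\end{corollary}

\begin{remark}
For example, Corollary \ref{prescribed} applies to binary and decimal expansions. The constants $c$ and $\rho$ are very small, and none of the exponents has been optimised. Our saving comes from the Burgess bound, and it is far too small to give Corollary \ref{missing} in base $10$.
\end{remark}

The same computation bounds additive twists of the second moment.

\begin{theorem}\label{minor}
Let $Q\ge1$, and suppose that $\|q\theta\|>Q/X$ for all integers $1\le q\le Q$. Then
\[
\sumf_{X\le\sigma D\le2X}L(\tfrac12,\chi_D)^2e(D\theta)\ll_\eps X^{1+\eps}\big(Q^{-1}+X^{-1/2400}\big).
\]
\end{theorem}

\section{Preliminaries}\label{preliminaries}

Throughout, $\nu\in\{1,2\}$, $X$ is large, and $\eps>0$ is arbitrarily small and may change from line to line. Implied constants may depend on $B$ and $\eps$. We call a quantity negligible if it is $O_A(X^{-A})$ for every $A$.

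We write $n^*$ for the square-free number such that $n/n^*$ is a square, and $m(n)$ for the product of the odd primes that divide $n$ exactly once. For $n\ge1$, $(\frac Dn)$ is the Kronecker symbol.

\subsection{Quadratic Dirichlet $L$-functions}

Let $\kappa=0$ if $\sigma=+1$ and $\kappa=1$ if $\sigma=-1$. For a fundamental discriminant $D\neq 1$ of sign $\sigma$, put
\[
\gamma(z)=\pi^{-z/2}\frac{\Gamma(\frac14+\frac{\kappa+z}2)}{\Gamma(\frac14+\frac\kappa2)},\qquad\Lambda(z,D)=|D|^{z/2}\gamma(z)L(\tfrac12+z,\chi_D).
\]
This is an even entire function of $z$, which decays exponentially in vertical strips. We work with shifts on the circles
\begin{equation}\label{circles}
|\alpha_1|=1/\LL,\qquad|\alpha_2|=2/\LL,
\end{equation}
and all estimates are uniform in them. The mean of $\prod_{i\le\nu}\Lambda(\alpha_i,D)$ over these circles is $L(\frac12,\chi_D)^\nu$.

Define
\[
H_1(z_1)=\frac{2z_1\gamma(z_1)}{z_1^2-\alpha_1^2},\qquad
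H_2(z_1,z_2)=\frac{2z_1\gamma(z_1)}{z_1^2-\alpha_1^2}\cdot\frac{2z_2\gamma(z_2)}{z_2^2-\alpha_2^2}\cdot\frac{z_1^2-z_2^2}{\alpha_1^2-\alpha_2^2},
\]
and
\[
V_\nu(x_1,\dots,x_\nu)=\frac1{(2\pi i)^\nu}\int_{\operatorname{Re}z_j=1}H_\nu(\mathbf z)\prod_{j\le\nu}x_j^{-z_j}\,dz_j.
\]
Inserting zeros into such weights to cancel poles is a familiar device; see \cite{Yo}, \cite{HY}. Here the zero along $z_1=z_2$ gives \eqref{vanish} below.

\begin{lemma}\label{afe}
For $D$ as above we have
\begin{equation}\label{afeeq}
\prod_{i\le\nu}\Lambda(\alpha_i,D)=\sum_{n_1,\dots,n_\nu\ge1}\frac1{\sqrt{n_1\cdots n_\nu}}\leg D{n_1\cdots n_\nu}V_\nu\Big(\frac{n_1}{\sqrt{|D|}},\dots,\frac{n_\nu}{\sqrt{|D|}}\Big).
\end{equation}
For fixed $j_i,A\ge0$,
\begin{equation}\label{Vbound}
\prod_i\Big(x_i\frac\partial{\partial x_i}\Big)^{j_i}V_\nu(\mathbf x)\ll\LL^3\prod_ix_i^{-3/\LL}(1+x_i)^{-A}.
\end{equation}
For all $x_1,x_2>0$,
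\begin{equation}\label{vanish}
\int_0^\infty V_2(x_1t,x_2/t)\frac{dt}t=0.
\end{equation}
\end{lemma}

\begin{proof}
Let $f$ be even, entire and rapidly decaying in vertical strips, and let $0<|\alpha|<1$. Moving the contour to $\operatorname{Re}z=-1$ and replacing $z$ by $-z$ gives
\[
\frac1{2\pi i}\int_{(1)}f(z)\frac{2z\,dz}{z^2-\alpha^2}=f(\alpha).
\]
We apply this to $\Lambda(z_1,D)$, or in each variable to $\Lambda(z_1,D)\Lambda(z_2,D)(z_1^2-z_2^2)$. Expanding the Dirichlet series gives \eqref{afeeq}.

If $\operatorname{Re}z_i\ge3/\LL$ then $|z_i^2-\alpha_i^2|\gg|z_i|^2$. Hence $H_1\ll|\gamma(z_1)/z_1|$ and
\[
H_2\ll\LL^2\big(|z_1/z_2|+|z_2/z_1|\big)|\gamma(z_1)\gamma(z_2)|.
\]
Moving each contour to real part $3/\LL$ or $A+3/\LL$ proves \eqref{Vbound}. Finally, by Fourier inversion in $\operatorname{Im}(z_1-z_2)$, the integral in \eqref{vanish} equals $\frac1{2\pi i}\int_{(1)}H_2(z,z)(x_1x_2)^{-z}dz$, and $H_2(z,z)=0$.
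\end{proof}

\subsection{Preliminary lemmas}

For odd $m>0$, let $\epsilon_m=1$ or $i$ according as $m\equiv1$ or $3\pmod4$.

\begin{lemma}[Poisson summation]\label{poisson}
Let $m>0$ be odd and square-free, let $f$ be smooth and compactly supported, and put $\widehat f(\xi)=\int f(x)e(-x\xi)dx$. Then
\[
\sum_{D\in\mathbb Z}\leg Dm e(D\theta)f(D)=\frac{\epsilon_m}{\sqrt m}\sum_{k\in\mathbb Z}\leg km\widehat f\Big(\frac km-\theta\Big).
\]
\end{lemma}

\begin{proof}
Insert $(\frac Dm)=(\epsilon_m\sqrt m)^{-1}\sum_{a\bmod m}(\frac am)e(aD/m)$, apply the classical Poisson formula, and use $(\frac{-1}m)=\epsilon_m^2$.
\end{proof}

The next lemma is an elementary substitute for Kubota's transformation law for the Jacobi symbol \cite{Ku}.

\begin{lemma}\label{line}
Let $q\ge1$ and $(a,q)=1$. For an integer $k$ and an odd $m>0$, put $v=qk-am$, $g=(q,v)=(q,m)$ and
\[
\psi(k,m)=\leg kg\leg{qv/g^2}{m/g}.
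\]
If $m$ is square-free, then $\psi(k,m)=(\frac km)$.
\end{lemma}

\begin{proof}
Since $m$ is square-free, $m/g$ is coprime to $q$. Also $qv/g^2\equiv(q/g)^2k\pmod{m/g}$. So the second factor is $(\frac k{m/g})$.
\end{proof}

\begin{lemma}[The Burgess bound]\label{burgess}
Let $P>0$ be odd, and let $t_0,u$ be integers with $P^*\nmid u$. If $T\geq 1$ and $I$ is an interval of length at most $T$, then
\[
\sum_{s\in I}\leg{t_0+us}P\ll T^{5/6}P^{7/144+\eps}.
\]
\end{lemma}

\begin{proof}
Burgess \cite{Bu} proved that the sum of a primitive character to a cube-free modulus $q>1$ over such an interval is $\ll T^{1-1/r}q^{(r+1)/(4r^2)+\eps}$ for each fixed $r\ge1$. We take $r=6$. The primes dividing $(P,u)$ contribute a constant factor to our summand. After translating $s$, what remains is $\pm(\frac s{P'})$ for a non-square divisor $P'$ of $P$. This character has square-free conductor greater than $1$. Passing to the primitive character by M\"obius inversion costs a factor $\tau(P)$.
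\end{proof}

\begin{lemma}\label{hb}
For fixed $\frac12\le\beta\le1$,
\[
\sumf_{1<|D|\le T}|L(\beta+it,\chi_D)|^4\ll\big(T(1+|t|)\big)^{1+\eps}.
\]
\end{lemma}

\begin{proof}
This is contained in Theorem 2 of Heath-Brown \cite{HB}.
\end{proof}

The \emph{Fourier norm} of a periodic function on $\mathbb Z$ is the sum of the absolute values of its coefficients in the expansion in the functions $e(D\theta)$. It is submultiplicative, and the indicator function of a residue class has Fourier norm $1$.

\begin{lemma}\label{norms}
The function $D\mapsto(\frac Dn)$ has Fourier norm at most $\tau(n)\sqrt{n^*}$. Moreover, for $T\ge1$,
\[
\sum_{\substack{n\le X^2\\m(n)\le T}}\frac1{\sqrt n}\ll T^{1/2}X^\eps,\qquad\sum_{\substack{n\le X^2\\m(n)\le T}}\sqrt{\frac{n^*}n}\ll TX^\eps.
\]
\end{lemma}

\begin{proof}
The Fourier norm of $(\frac\cdot p)^j$ is $\sqrt p$ for odd $j$ and at most $2$ for even $j$. For the sums, write $n=m(n)r$ with $m(r)=1$. The sum of $\sqrt{r^*/r}$ over such $r\le X^2$ is $\ll\prod_{p\le X^2}(1+2/p+O(p^{-2}))\ll\LL^2$.
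\end{proof}

\section{Computing the twisted moments}\label{twisted}

Let $1\le y\le X^{1/20000}$ and $|a_\ell|\le1$, and put $M(D)=\sum_{\ell\le y}a_\ell\ell^{-1/2}(\frac D\ell)$. Define
\begin{equation}\label{Rdef}
R_\nu(t)=\sum_{\ell_1,\dots,\ell_\nu\le y}\ \sum_{n_1,\dots,n_\nu\ge1}\EE\,\XX\Big(\prod_i\ell_in_i\Big)V_\nu\Big(\frac{n_1}{\sqrt t},\dots,\frac{n_\nu}{\sqrt t}\Big)\prod_i\frac{a_{\ell_i}}{\sqrt{\ell_in_i}}
\end{equation}
and
\[
\Sigma(w)=\sum_{\substack{1<q\le X^{1/25}\\(q,B)=1}}q^{-1+\eps}\sums_{a\bmod q}F_w\Big(\frac aq\Big).
\]

\begin{proposition}\label{prop}
For every $w:\mathcal D(X)\to\mathbb C$,
\begin{align*}
\sumf_Dw(D)M(D)^\nu\prod_{i\le\nu}\Lambda(\alpha_i,D)&=\mathfrak s\sum_Dw(D)R_\nu(|D|)\\
&\quad+O\big(\NN(w)y^2X^{-1/2400+\eps}+\LL^{13}\Sigma(w)\big).
\end{align*}
\end{proposition}

Put
\[
\eta=\frac1{600},\qquad Y=X^\eta.
\]
The right side of \eqref{afeeq} makes sense for every integer $D\ne0$. We write it as $E_1(D)+E_2(D)$, where $E_1$ contains the terms with $m(n_1\cdots n_\nu)\le Y$ and $E_2$ contains the rest.

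\subsection{Evaluating the contribution of $E_1(D)$}

Let
\[
\delta(n)=\max_t\bigg|\sumf_{|D|\le t}w(D)\leg Dn-\mathfrak s\,\EE\XX(n)\sum_{|D|\le t}w(D)\bigg|.
\]
We first show that
\begin{equation}\label{typeI}
\sum_{\substack{n\le X^2\\m(n)\le X^{1/500}}}\frac{\tau_4(n)}{\sqrt n}\delta(n)\ll\NN(w)X^{-1/400}+\LL^{10}\Sigma(w).
\end{equation}
For $p|B$ we have $(\frac Dp)=\XX(p)$ on $\mathcal D(X)$, so it suffices to consider $(n,B)=1$. Then, for $D\in\mathcal D(X)$,
\begin{equation}\label{sieve}
\mathbf 1_{D\text{ fundamental}}\leg Dn=\leg D{n^*}\sum_{\substack{d|n\\(d,n^*)=1}}\ \sum_{(f,Bn)=1}\mu(d)\mu(f)\mathbf 1_{df^2|D}.
\end{equation}
Fourier inversion gives $|w(D)|\le\NN(w)/X$. So the sum of $|w(D)|$ over the multiples of any integer $j\ge1$ is $O(\NN(w)/j)$. By Lemma \ref{norms}, the terms in which one of $n^*,d,f$ exceeds $X^{1/100}$ contribute to \eqref{typeI}
\[
\ll\NN(w)X^\eps\big(X^{\frac1{500}-\frac1{200}}+X^{\frac1{1000}-\frac1{100}}\big)\ll\NN(w)X^{-1/400}.
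\]

In the other terms we expand $(\frac D{n^*})\mathbf 1_{df^2|D}$ in additive characters. The frequencies are the reduced fractions $a/q$ with $n^*\mid q\mid n^*df^2$, so $q\le X^{1/25}$ and $(q,B)=1$. Each coefficient has absolute value $(\sqrt{n^*}df^2)^{-1}$.

The frequency zero occurs only when $n$ is a square. Completing the sums over $d$ and $f$, with the same error as above, its coefficient becomes
\[
\prod_{p|n}(1-p^{-1})\prod_{p\nmid Bn}(1-p^{-2})=\mathfrak s\,\EE\XX(n).
\]
For $q>1$, the total coefficient of $F_w(a/q)$ is at most
\[
\sum_{\substack{n,d,f\\n^*\mid q\mid n^*df^2}}\frac{\tau_4(n)\mu^2(df)}{\sqrt{nn^*}\,df^2},
\]
where $n\le X^2$, and $d,f\leq X^{1/100}$ are as in \eqref{sieve}. We bound this by an Euler product over $p\le X^2$. The factor at $p$ is $1+10/p+O(p^{-2})$ if $p\nmid q$. It is $O(p^{-1})$ if $p\,\|\,q$, is $p^{-2}$ if $p^2\|q$, and is $0$ if $p^3|q$. So the coefficient is $O(\LL^{10}q^{-1+\eps})$, which proves \eqref{typeI}.

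Now expand $M(D)^\nu E_1(D)$ and put $n=\prod\ell_in_i$. The terms with some $n_i>X^{3/5}$ are negligible. In the others $n\le X^2$ and $m(n)\le Yy^2\le X^{1/500}$. By \eqref{Vbound}, the weight $V_\nu$ has size and total variation $O(\LL^3)$ for $X\le|D|\le2X$. So we may apply \eqref{typeI} after partial summation.

If $\EE\XX(n)\ne0$ then $m(n_1\cdots n_\nu)$ divides $B\prod\ell_i$, which is less than $Y$. Hence the condition defining $E_1$ can be dropped from the main term, and
\begin{equation}\label{E1}
\sumf_Dw(D)M(D)^\nu E_1(D)=\mathfrak s\sum_Dw(D)R_\nu(|D|)+O\big(\NN(w)X^{-1/400+\eps}+\LL^{13}\Sigma(w)\big).
\end{equation}

\subsection{Bounding the contribution of $E_2(D)$}

Fix a smooth function $\Phi$ supported in $[\frac12,3]$ and equal to $1$ on $[1,2]$. We shall prove that, uniformly in $\theta$,
\begin{equation}\label{E2}
\sumf_{D\equiv D_0\,(B)}\Phi\Big(\frac{\sigma D}X\Big)E_2(D)e(D\theta)\ll X^{1+\eps}Y^{-1/4}.
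\end{equation}
By Lemma \ref{norms}, $M^\nu$ has Fourier norm $O(y^2X^\eps)$. Expanding both $w$ and $M^\nu$ in additive characters, we see that \eqref{E1} and \eqref{E2} imply Proposition \ref{prop}.

We detect fundamental discriminants by $\sum_{f^2|D,\,(f,B)=1}\mu(f)$, and split this sum at $Z=Y^{3/4}$.

\subsubsection{The range $f>Z$}

Here $D=D_1f_1^2$, where $f_1>Z$ and $D_1$ is a fundamental discriminant or $1$. There are $O(X/Z)$ such $D$, and each arises from $O(X^\eps)$ values of $f$. Lemma \ref{norms} gives $E_1(D)\ll Y^{1/2}X^\eps$. Also
\[
E_1(D)+E_2(D)=\frac1{(2\pi i)^\nu}\int H_\nu(\mathbf z)\prod_j|D|^{z_j/2}L\Big(\frac12+z_j,\leg D\cdot\Big)dz_j,
\]
and we move the contours to real part $\eps$. If $D_1\neq1$ there are no poles, and the $L$-functions are $\ll X^\eps|L(\frac12+z_j,\chi_{D_1})|$. By Lemma \ref{hb} and H\"older's inequality, these $D$ contribute $O(X^{1+\eps}/Z)$ in absolute value.

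If $D_1=1$ we cross poles at $z_j=\frac12$. The double residue vanishes because $H_2(\frac12,\frac12)=0$. So each of the $O(X^{1/2})$ squares contributes $O(X^{1/4+\eps})$. Altogether, the range $f>Z$ contributes $O(X^{1+\eps}Y^{1/2}/Z)$ to \eqref{E2}, which is acceptable.

\subsubsection{The range $f\le Z$}

The truncated sum over $f$, multiplied by the indicator function of $D_0$ modulo $B$, has Fourier norm at most $Z$. So it is enough to show that, uniformly in $\theta$,
\begin{equation}\label{E2all}
\sum_{D\in\mathbb Z}\Phi\Big(\frac{\sigma D}X\Big)E_2(D)e(D\theta)\ll X^{1-\eta+\eps}.
\end{equation}
From now on we write the formulas for $\nu=2$; for $\nu=1$ the variables with index $2$ are omitted.

Write $n_i=r_im_i$ with $m_i=(n_i,m(n_1n_2))$, and put $r=r_1r_2$ and $m=m_1m_2$. The conditions on the new variables are that $m(r)=1$ and that $m>Y$ is square-free and coprime to $2r$. The terms with some $r_i>X$ are negligible. We expand $(\frac Dr)$ in additive characters, and use Lemma \ref{norms} with $T=1$ to sum over $r_1,r_2$. Then \eqref{E2all} follows from the bound
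\begin{equation}\label{Sbound}
S\ll X^{-\eta+\eps},
\end{equation}
uniformly in $\theta$ and $r_1,r_2\le X$, where
\[
S=\frac1X\sum_{\substack{m_1,m_2\\m>Y,\ (m,2r)=1}}\frac{\mu^2(m)}{\sqrt m}\sum_{D\in\mathbb Z}\leg Dme(D\theta)\Phi\Big(\frac{\sigma D}X\Big)V_2\Big(\frac{r_1m_1}{\sqrt{|D|}},\frac{r_2m_2}{\sqrt{|D|}}\Big).
\]

\section{Estimating the dual sum}\label{dual}

We now prove \eqref{Sbound}. Lemma \ref{poisson} gives
\begin{equation}\label{Sdual}
S=\sum_{\substack{m_1,m_2\\m>Y,\ (m,2r)=1}}\frac{\epsilon_m\mu^2(m)}m\sum_{k\in\mathbb Z}\leg kmW\Big(m_1,m_2;X\Big(\frac km-\theta\Big)\Big),
\end{equation}
where
\[
W(x_1,x_2;\xi)=\int_{\mathbb R}\Phi(\sigma x)V_2\Big(\frac{r_1x_1}{\sqrt{X|x|}},\frac{r_2x_2}{\sqrt{X|x|}}\Big)e(-x\xi)\,dx.
\]
For $x_1x_2\ge1$, \eqref{Vbound} and integration by parts give
\begin{equation}\label{Wbound}
W(x_1,x_2;\xi)\ll_A\LL^3(1+|\xi|)^{-A}\prod_i\Big(1+\frac{r_ix_i}{\sqrt X}\Big)^{-A}.
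\end{equation}
The same bound holds after any fixed number of applications of $x_i\partial/\partial x_i$ and $\partial/\partial\xi$. By \eqref{vanish},
\begin{equation}\label{Wvanish}
\int_0^\infty W(t,x/t;\xi)\frac{dt}t=0\qquad\text{for all }x>0,\ \xi\in\mathbb R.
\end{equation}

Fix a smooth function $\omega$ with values in $[0,1]$, equal to $0$ on $(0,1]$ and to $1$ on $[2,\infty)$. Inserting the factors $1-\omega(m/X^{1-\eta})$ and $\omega(m/X^{1-\eta})$ into \eqref{Sdual}, we write $S=S_1+S_2$.

\subsection{The range $Y<m\le2X^{1-\eta}$}

Only reduced fractions $k/m$ contribute. Those with $K<m\le2K$ are spaced by at least $(2K)^{-2}$, so the sum of $(1+X|k/m-\theta|)^{-2}$ over them is $O(1+K^2/X)$. Summing over dyadic ranges, we get
\begin{equation}\label{S1}
S_1\ll X^\eps\max_{Y\le K\le2X^{1-\eta}}\Big(\frac1K+\frac KX\Big)\ll X^{-\eta+\eps}.
\end{equation}
If $\nu=1$ then $S_2$ is negligible by \eqref{Wbound}. So we assume that $\nu=2$ for the rest of the section.

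\subsection{The range $m>X^{1-\eta}$ on the major arcs}\label{majorarcs}

Suppose that there are integers $a,q$ with
\begin{equation}\label{major}
1\le q\le X^{1/30},\qquad|q\theta-a|\le X^{1/30-1}.
\end{equation}
We may take $(a,q)=1$. We may also assume that $r\le X^{2\eta}$, since otherwise $S_2$ is negligible by \eqref{Wbound}.

Put $v=qk-am$. If $v=0$ and $(k,m)=1$ then $m=q$, so these terms do not occur. The terms with $|v|>X^{1/25}$ are negligible, since for them either $m>X^{1+\eps}$ or $|k-\theta m|\gg X^{1/150}$.

In the remaining terms we replace $(\frac km)$ by the function $\psi(k,m)$ of Lemma \ref{line}, and then insert $\mu^2(m)=\sum_{f^2|m}\mu(f)$. By \eqref{Wbound}, the terms with $f>Y$ contribute
\begin{equation}\label{tail}
\ll X^\eps\sum_{f>Y}\ \sum_{\substack{m\le X^{1+\eps}\\f^2|m}}\frac{\tau(m)}m\ll X^{-\eta+\eps}.
\end{equation}

For fixed $v$ and $f\le Y$, we are left with
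\begin{equation}\label{periodic}
\sum_{m_1,m_2\geq 1}C(m_1m_2)G(m_1,m_2).
\end{equation}
Here $C(m)=\epsilon_m\psi((am+v)/q,m)$ if $(m,2r)=1$, $f^2|m$ and $q|am+v$, and $C(m)=0$ otherwise. The weight is
\[
G(x_1,x_2)=\frac{\omega(x_1x_2/X^{1-\eta})}{x_1x_2}\,W\Big(x_1,x_2;X\Big(\frac v{qx_1x_2}+\frac aq-\theta\Big)\Big).
\]
We have $|C|\le1$. For $j\neq0$ the symbol $(\frac j\cdot)$ has period $4|j|$ on the odd positive integers. Since $g=(q,v)$ is fixed, it follows that $C$ has period $4q^2|v|rf^2\ll X^{1/8}$.

Extended by zero, $G$ is a Schwartz function on $\mathbb R^2$. Each application of $x_i\partial/\partial x_i$ costs a factor $O(X^{\eta+1/25})$. On the support of $G$ we have $x_1^{-1}\le x_2X^{\eta-1}$, and symmetrically. So \eqref{Wbound} gives
\[
\iint\Big|\frac{\partial^jG}{\partial x_i^j}\Big|\,dx_1dx_2\ll_jX\big(X^{2\eta+\frac1{25}-\frac12}\big)^j\ll X^{1-j/3}\qquad(i=1,2).
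\]
We split $m_1$ and $m_2$ into residue classes modulo the period of $C$ and apply Poisson summation. As $\frac18<\frac13$, the non-zero frequencies are negligible. The zero frequency is a multiple of
\[
\iint G=\int_0^\infty\omega\Big(\frac x{X^{1-\eta}}\Big)\int_0^\infty W\Big(t,\frac xt;X\Big(\frac v{qx}+\frac aq-\theta\Big)\Big)\frac{dt}t\,\frac{dx}x,
\]
which is zero by \eqref{Wvanish}. Thus \eqref{periodic} is negligible, and $S_2\ll X^{-\eta+\eps}$.

\subsection{The range $m>X^{1-\eta}$ on the minor arcs}

Suppose now that \eqref{major} has no solution. Let $N=X^{1/2+\eps}$ and $\Delta=X^{3\eps}$, with the same $\eps$ in both. With a negligible error we restrict $S_2$ to
\begin{equation}\label{box}
m_1,m_2\le N,\qquad|k-\theta m_1m_2|\le\Delta.
\end{equation}
Fix an odd square-free $m_1$ coprime to $r$, with $X^{1-\eta}/N\le m_1\le N$, and let $S_2(m_1)$ be its contribution. By Dirichlet's theorem there are coprime $a,q$ with $1\le q\le N^{1/2}$ and $|qm_1\theta-a|\le N^{-1/2}$. Put
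\[
U=q+N|qm_1\theta-a|\le2N^{1/2},\qquad v=qk-am_2.
\]
Since $v=q(k-\theta m_1m_2)+m_2(qm_1\theta-a)$, we have $|v|\le\Delta U$. If $v=0$ and $(k,m_2)=1$, then $m_2=q$ and $m\le N^{3/2}<X^{1-\eta}$. So we may assume that $v\ne0$.

By Lemma \ref{line} we may replace $(\frac km)$ by $(\frac k{m_1})\psi(k,m_2)$. Keeping the condition that $m_2$ is odd, we then insert
\[
\mu^2(m_2)\mathbf 1_{(m_2,rm_1)=1}=\sum_{d|rm_1}\sum_f\mu(d)\mu(f)\mathbf 1_{[d,f^2]\mid m_2}.
\]
As in \eqref{tail}, the terms with $f>Y$ contribute $O(X^{-\eta+\eps})$ after summing over $m_1$. We remove them from $S_2(m_1)$.

\subsubsection{Summing along a line}

Fix $v$, $d$ and $f\le Y$. The solutions of $qk-am_2=v$ are
\[
(k,m_2)=(k_0+at,\ m_0+qt),\qquad t\in\mathbb Z.
\]
The conditions \eqref{box} and $m_2\ge1$ restrict $t$ to an interval of length at most
\[
\min\Big(\frac Nq,\frac{2\Delta}{|qm_1\theta-a|}\Big)\le T:=\frac{4\Delta N}U.
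\]
On this interval $m_2$ and $k/m_2=a/q+v/(qm_2)$ are monotonic in $t$. So by \eqref{Wbound} the weight $\omega(m/X^{1-\eta})W/m$ has size and total variation $O(X^{\eta-1+\eps})$, and we remove it by partial summation.

Let $h=(qm_1,v)$. Let $P_1$ be the product of the primes dividing $m_1$ but not $av$, and let $P_2$ be the largest positive divisor of $v$ coprime to $2qm_1$. Put $P=P_1P_2$. Then
\[
(P_1,P_2)=(P,8h)=1,\qquad P\le\Delta NU.
\]
We claim that, on each residue class of $t$ modulo $8h$ for which $m_2$ is odd,
\begin{equation}\label{character}
\epsilon_m\leg k{m_1}\psi(k,m_2)=C_0\leg{t+t_0}P,
\end{equation}
where $t_0$ and $C_0$ are constant and $|C_0|\le1$.

To see this, put $g=(q,v)$ and $m'=m_2/g$. On the class, $k$ is constant modulo $h$ and $m'$ is constant modulo $8hq/g$. As $g|h$, the factors $\epsilon_m$, $(\frac kg)$ and $(\frac{q/g}{m'})$ are constant.

Next, $v/g$ is $\pm P_2$ times a product of primes dividing $2h$. So by quadratic reciprocity $(\frac{v/g}{m'})$ is a constant multiple of $(\frac{m'}{P_2})$. Also, if a prime $p|m_1$ divides $a$ or $v$, then $k$ is constant modulo $p$. So $(\frac k{m_1})$ is a constant multiple of $(\frac k{P_1})$.

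Finally, $k$ and $m'$ are linear in $t$, with slopes $a$ and $q/g$ that are coprime to $P_1$ and $P_2$ respectively. The Chinese remainder theorem now gives \eqref{character}.

The condition $[d,f^2]\mid m_2$ either has no solutions or restricts $t$ to one residue class, modulo $u$ say. If $P^*|u$, there are at most $T/P^*+1$ values of $t$. Otherwise we split this class into at most $8h$ classes modulo $[u,8h]$. This modulus is not divisible by $P^*$, so Lemma \ref{burgess} applies to each class. Summing over $d$, $f$ and $v$, we obtain
\begin{equation}\label{lines}
S_2(m_1)\ll X^{2\eta-1+\eps}\sum_{0<|v|\le\Delta U}\Big(hT^{5/6}(NU)^{7/144}+\frac T{P^*}\Big).
\end{equation}

\subsubsection{Summing over the lines}

We have $\sum_vh\ll\Delta U\tau(qm_1)$. So the first term in the sum in \eqref{lines} contributes
\begin{equation}\label{first}
\ll X^\eps N^{127/144}U^{31/144}\ll X^\eps N^{95/96}\ll NX^{-1/192+\eps}.
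\end{equation}
We show that the second term satisfies the same final bound.

Suppose first that $U\ge X^{1/96}$. Write $|v|=v_1P_2^*j^2$, where every prime factor of $v_1$ divides $2qm_1$. Since $P^*\ge P_2^*$, counting the values of $j$ gives
\[
\sum_v\frac1{P^*}\ll(\Delta U)^{1/2}\prod_{p|2qm_1}(1-p^{-1/2})^{-1}\sum_{n\ge1}n^{-3/2}\ll X^\eps U^{1/2}.
\]
Hence $\sum_vT/P^*\ll X^\eps NU^{-1/2}\ll NX^{-1/192+\eps}$.

Suppose next that $U<X^{1/96}$, and put $q_1=m_1/(m_1,a)$. Then
\[
\Big|qq_1\theta-\frac a{(m_1,a)}\Big|\le\frac{q_1U}{Nm_1}\le q_1UX^{\eta-1}.
\]
If $q_1\le X^{1/48}$, then $qq_1\le q_1U\le X^{1/32}$. As $\frac1{32}+\eta<\frac1{30}$, this would give a solution of \eqref{major}. So $q_1>X^{1/48}$, and
\[
P^*\ge P_1\ge q_1/|v|\ge X^{1/96}/\Delta.
\]
Hence $\sum_vT/P^*\ll NX^{-1/96+\eps}$ in this case.

\subsection{Combining the ranges}

On the minor arcs, summing \eqref{lines} over $m_1\le N$ gives
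\[
S_2\ll X^{-\eta+\eps}+X^{2\eta-1/192+\eps}\ll X^{-\eta+\eps},
\]
since $3\eta=\frac1{200}<\frac1{192}$. Section \ref{majorarcs} gives the same bound on the major arcs. Together with \eqref{S1}, this proves \eqref{Sbound} and completes the proof of Proposition \ref{prop}.

\section{Computing the mollified moments}\label{mollified}

We now prove Theorem \ref{main}. The term $n=1$ of \eqref{typeI} gives the number of fundamental discriminants in $\mathcal A$. By \eqref{hyp}, and since $\frac1{4000}+\frac1{10000}<\frac1{2400}$, the error terms in Proposition \ref{prop} are $o(1)$. As $w$ is a probability measure, it remains to evaluate $R_\nu(t)$ uniformly for $X\le t\le2X$. We use contour integrals of ratios, as in \cite{CS}. Write $\alpha_i=\beta_i/\LL$, so that $|\beta_1|=1$ and $|\beta_2|=2$.

\subsection{Evaluating $R_\nu(t)$ with a mollifier}

Take $\lambda=1/20000$, $y=X^\lambda$ and
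\[
a_\ell=\mu(\ell)\Big(\frac{\log(y/\ell)}{\log y}\Big)^{20}.
\]
By Mellin inversion in \eqref{Rdef},
\begin{equation}\label{Rint}
R_\nu(t)=\frac1{(2\pi i)^{2\nu}}\iint H_\nu(\mathbf z)\mathcal Z(\mathbf z;\mathbf u)\prod_{j\le\nu}\frac{20!\,t^{z_j/2}y^{u_j}}{(\log y)^{20}u_j^{21}}\,dz_j\,du_j,
\end{equation}
where all contours have real part $3/\LL$, and
\[
\mathcal Z(\mathbf z;\mathbf u)=\prod_p\EE\prod_{j\le\nu}\frac{1-\XX(p)p^{-1/2-u_j}}{1-\XX(p)p^{-1/2-z_j}}.
\]
For $p\nmid B$ only even powers of $\XX(p)$ contribute. Comparing the quadratic terms, we find that
\[
\mathcal Z(\mathbf z;\mathbf u)=\frac{\prod_{i\le j}\zeta(1+z_i+z_j)\prod_{i<j}\zeta(1+u_i+u_j)}{\prod_{i,j}\zeta(1+z_i+u_j)}\,\mathcal B(\mathbf z;\mathbf u).
\]
When all real parts are at least $-\frac18$, the Euler factors of $\mathcal B$ are $1+O(p^{-3/2})$, so $\mathcal B$ is holomorphic and bounded there. Every Euler factor of $\mathcal B$ equals $1$ at the origin, including those with $p|B$.

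On the contours in \eqref{Rint} we have $\mathcal Z\ll\LL^8$ and $\int|H_\nu|\ll\LL^3$. So we may restrict to $|\operatorname{Im}u_j|\le1$, with an error $O(\LL^{-9})$.

Next we move the part $|\operatorname{Im}z_j|\le\LL$ of each $z_j$-contour to real part $-c_1/\log\LL$, where $c_1>0$ is small. By the classical zero-free region, the functions $1/\zeta(1+z_i+u_j)$ are holomorphic and $O(\LL)$ in the region crossed. The poles of $\prod_{i\le j}\zeta(1+z_i+z_j)$ are cancelled by zeros of $H_\nu$. So the only poles crossed are at $z_j=\pm\alpha_j$.

On the new contours, either $|t^{z_j/2}|\le X^{-c_1/(2\log\LL)}$, or $|\operatorname{Im}z_j|\ge\LL$ and $\gamma(z_j)$ is exponentially small. The other factors grow at most polynomially in $\LL$ and the $|z_i|$. So these contours contribute $o(1)$.

In the residues we substitute $u_j=s_j/\LL$. Then $1/\zeta(1\pm\alpha_i+u_j)\ll|s_j|/\LL$, and each zeta factor in the numerator is $O(\LL)$. Thus $\mathcal Z\ll\prod_j|s_j|^2$. By dominated convergence, $R_\nu(t)=I_\nu(\boldsymbol\beta)+o(1)$ uniformly in $t$ and $\boldsymbol\beta$, where
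\[
I_\nu(\boldsymbol\beta)=\sum_{b_i=\pm\beta_i}\frac{e^{\sum_ib_i/2}}{\prod_{i\le j}(b_i+b_j)}\cdot\frac1{(2\pi i)^\nu}\int_{\operatorname{Re}s_j=3}\frac{\prod_{i,j}(b_i+s_j)}{\prod_{i<j}(s_i+s_j)}\prod_j\frac{20!\,e^{\lambda s_j}}{\lambda^{20}s_j^{21}}\,ds_j.
\]
These functions do not depend on $B$, $D_0$ or $\sigma$. We have
\[
I_1(\beta_1)=\cosh\frac{\beta_1}2+\frac{20}\lambda\cdot\frac{\sinh(\beta_1/2)}{\beta_1},
\]
and $|I_2|\le C_2$ on $|\beta_1|=1$, $|\beta_2|=2$, for an absolute constant $C_2>0$. Averaging Proposition \ref{prop} over the circles \eqref{circles}, we get
\begin{align*}
\frac1{\mathfrak s|\mathcal A|}\sumf_{D\in\mathcal A}L(\tfrac12,\chi_D)M(D)&=1+\frac{10}\lambda+o(1),\\
\frac1{\mathfrak s|\mathcal A|}\sumf_{D\in\mathcal A}L(\tfrac12,\chi_D)^2M(D)^2&\le C_2+o(1).
\end{align*}
The numbers $L(\frac12,\chi_D)M(D)$ are real. So the Cauchy--Schwarz inequality gives the non-vanishing statement, with $c=(1+10/\lambda)^2/C_2$.

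\subsection{Evaluating $R_\nu(t)$ without a mollifier}

Take $y=1$ and $M=1$. Then \eqref{Rint} holds without the variables $u_j$ and the factors that accompany them. The function $\mathcal Z$ becomes $\prod_{i\le j}\zeta(1+z_i+z_j)$ times an Euler product, which is holomorphic and bounded for $\operatorname{Re}z_j\ge-\frac18$ and equals $\mathfrak a_\nu$ at the origin. The same contour shift gives
\[
R_\nu(t)=\mathfrak a_\nu\LL^{\nu(\nu+1)/2}\bigg(\sum_{b_i=\pm\beta_i}\frac{e^{\sum_ib_i/2}}{\prod_{i\le j}(b_i+b_j)}+o(1)\bigg).
\]
Let $\phi(x)=x^{-1}\sinh(x/2)=\frac12+\frac{x^2}{48}+\cdots$. For $\nu=1$ and $\nu=2$ the sum above equals
\[
\phi(\beta_1)\qquad\text{and}\qquad\frac{\phi(\beta_1+\beta_2)-\phi(\beta_1-\beta_2)}{2\beta_1\beta_2}
\]
respectively. These functions are entire, with values $\frac12$ and $\frac1{24}$ at the origin. Averaging over \eqref{circles} completes the proof of Theorem \ref{main}.

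\section{Proof of Theorem \ref{minor}}\label{additive}

Take $B=16$ and consider each of the six possible classes $D_0$. We apply Proposition \ref{prop} with $\nu=2$, $y=1$, $M=1$ and $w(D)=e(D\theta)/X$. Then $\NN(w)\ll\LL$, and
\[
F_w(a/q)\ll\min\Big(1,\frac1{X\|16(\theta+a/q)\|}\Big).
\]
By \eqref{Vbound} and Lemma \ref{norms}, $R_2$ has size and total variation $O(X^\eps)$ on $[X,2X]$. So the main term is $O(X^\eps F_w(0))$. After averaging over \eqref{circles}, it remains to bound
\[
\sum_{\substack{q\le X^{1/25}\\q\text{ odd}}}\frac1q\ \sums_{a\bmod q}F_w(a/q).
\]

The points $16a/q$ are $X^{-2/25}$-spaced modulo $1$. Hence all the terms, with at most one exception, contribute $O(X^{4/25-1})$ in total. Since $q\|16(\theta+a/q)\|\ge\|16q\theta\|$, the exceptional term is
\[
\ll\min\Big(\frac1q,\frac1{X\|16q\theta\|}\Big).
\]
This is $O(1/Q)$, trivially if $16q>Q$ and by hypothesis otherwise. The theorem follows.

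\section{Proofs of Corollaries \ref{missing} and \ref{prescribed}}\label{digits}

Fix $b\ge2$ and an integer $h\ge1$. Implied constants may now depend on both. Let
\begin{equation}\label{block}
A=\Big\{hb^n+\sum_{0\le i<n}c_ib^i:c_i\in\mathcal C_i\Big\},\qquad\mathcal C_i\subset\{0,\dots,b-1\},
\end{equation}
where one of the following holds.
\begin{enumerate}
\item[(M)] We have $b\ge10^{20000}$, and each $\mathcal C_i$ has $b-1$ elements.
\item[(P)] At most $\rho n$ of the $\mathcal C_i$ are singletons, and the others contain all $b$ digits. The set $\mathcal C_0$ consists of one digit, which is coprime to $b$.
\end{enumerate}
Here $\rho\le1/2000$ is a small absolute constant, chosen below.

Let $B=(2b)^4$. For $d\in A$ with $p^2\nmid d$ for all $p|B$, put $D=\sigma d$ if $\sigma d\equiv1\pmod4$, and $D=4\sigma d$ otherwise. Then $D$ is a fundamental discriminant exactly when $d$ is square-free, and in that case $\chi_D=\chi_{\sigma d}$.

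We split these $d$ into residue classes modulo $B$. Each class gives a set $\mathcal A\subset\mathcal D(X)$ for a suitable $D_0$, with $X=hb^n$ or $4hb^n$. We shall show that, for large $n$, every such set with $|\mathcal A|\ge|A|/n$ satisfies \eqref{hyp}. The arguments are versions of those of Bourgain \cite{Bo} and Maynard \cite{Ma2}.

\subsection{Bounding $\NN(w)$}

For a window $J=[s,s+l)$ of digit positions, let
\[
\Pi_J(\theta)=\prod_{i\in J}\frac1{|\mathcal C_i|}\Big|\sum_{x\in\mathcal C_i}e(xb^{i-s}\theta)\Big|,\qquad K_J=\sup_\theta\sum_{a\bmod b^l}\Pi_J\Big(\theta+\frac a{b^l}\Big).
\]
Then $b^l\int_0^1\Pi_J\le K_J$. For an adjacent window $J'=[s+l,s+l+l')$ we have $K_{J\cup J'}\le K_JK_{J'}$. This follows on writing $a=a'+b^{l'}a''$ and summing over $a''$ first.

A window of $l$ unrestricted digits has $K_J\le3+l\log b$, by the usual bound for a geometric sum. A single prescribed digit has $K_J=b$. A single position with one digit missing has $K_J\le\frac b{b-1}(4+\log b)$, and this is at most $b^{1/4200}$ when $b\ge10^{20000}$. We deduce that
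\begin{equation}\label{K}
K_J\ll b^{l/4200}\qquad\text{if $J$ contains at most $5\rho l$ singletons.}
\end{equation}
This is immediate in case (M). In case (P), use $3+l'\log b\le Cb^{l'/5000}$ for each run of $l'$ unrestricted digits, with $C\geq 1$ absolute. This gives $K_J\le C(Cb)^{5\rho l}b^{l/5000}$. Since $C\le b^{\log_2C}$, we obtain \eqref{K} for a sufficiently small absolute $\rho$.

Detecting the class of $d$ modulo $B$ by additive characters, we find that
\[
\NN(w)\ll nK_{[0,n)}\ll nX^{1/4200}.
\]
So the first condition in \eqref{hyp} holds.

\subsection{Bounding $F_w(a/q)$}

Let $J_0=[0,\lfloor n/2\rfloor)$. An initial segment of $A$ is a union of sets in which the digits outside $J_0$ are fixed and those in $J_0$ take all allowed values, together with $O(|A|X^{-1/4})$ further elements. Also, multiplication by $\pm1$ or $\pm4$ permutes the reduced residues modulo an odd $q$. So the second condition in \eqref{hyp} will follow if we show that, for each integer $j$,
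\begin{equation}\label{target}
\sum_{\substack{1<q\le X^{1/25}\\(q,B)=1}}\frac1{\sqrt q}\ \sums_{a\bmod q}\Pi_{J_0}\Big(\frac aq+\frac jB\Big)\ll n^{-24}.
\end{equation}

\subsubsection{The range $q>n^{50}$}

Consider $Q<q\le2Q$, where $n^{50}\le Q\le X^{1/25}$, and let $l$ be minimal with $b^l\ge4Q^2$. There are at least $n/(5l)$ disjoint windows of length $l$ in $J_0$. One of them, say $J=[s,s+l)$, contains at most $5\rho l$ singletons.

We have $\Pi_{J_0}(\theta)\le\Pi_J(b^s\theta)$, and the points $b^s(a/q+j/B)$ are $b^{-l}$-spaced modulo $1$. For any $b^{-l}$-spaced points $\theta_i$ and any trigonometric polynomial $f$ of degree at most $b^l$, Gallagher's inequality \cite{Ga} and Bernstein's inequality give
\[
\sum_i|f(\theta_i)|\le b^l\int_0^1|f|+\int_0^1|f'|\ll b^l\int_0^1|f|.
\]
So by \eqref{K} this range contributes $O(Q^{-1/2+1/2100})$. Summing over dyadic $Q$ gives $O(n^{-24})$.

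\subsubsection{The range $1<q\le n^{50}$}

Put $\theta=a/q+j/B$, and let $l$ be minimal with $b^l\ge Bn^{50}$. Then $\|b^i\theta\|\ge b^{-l}$ for all $i\ge0$. If $\|x\|<1/(2b)$ then $\|bx\|=b\|x\|$. Hence among any $l$ consecutive positions there is one with $\|b^i\theta\|\ge1/(2b)$.

There are at least $n/(10l)$ disjoint windows of length $2l$ in $J_0$ that each contain at most $10\rho l$ singletons. In each, take a position in the second half with $\|b^i\theta\|\ge1/(2b)$. Moving back by at most $10\rho l$ places, we reach a position $i'$ in the window at which $\mathcal C_{i'}$ is not a singleton. Since $\|bx\|\le b\|x\|$, we have $\|b^{i'}\theta\|\gg n^{-500\rho}$.

The set $\mathcal C_{i'}$ contains two consecutive digits, so its factor in $\Pi_{J_0}(\theta)$ is at most $1-c_2\|b^{i'}\theta\|^2$. Therefore
\[
\Pi_{J_0}(\theta)\le\exp\big(-c_3n^{1-1000\rho}/\log n\big),
\]
where $c_2,c_3>0$ depend only on $b$. As $\rho\le1/2000$, this completes the proof of \eqref{target}.

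\subsection{Combining the residue classes}

In both cases, $\gg_b|A|$ elements of $A$ satisfy $p^2\nmid d$ for all $p|B$, uniformly in $h$. Indeed, $\mathcal C_0$ contains a digit coprime to $b$, which deals with the primes dividing $b$. If $b$ is odd, then on varying one other unprescribed digit we see that at most half of its allowed values make $d$ divisible by $4$.

The classes with $|\mathcal A|<|A|/n$ contain $O(|A|/n)$ elements in total. We apply Theorem \ref{main} to the others. It follows that $A$ contains $\gg_b|A|$ square-free integers $d$, and that $L(\frac12,\chi_{\sigma d})\ne0$ for a proportion at least $c+o(1)$ of them. In case (P), letting $h$ run over the permitted leading digits, we obtain Corollary \ref{prescribed}.

For Corollary \ref{missing}, fix $j\ge1$ and choose $n$ with $b^{n+j}\le x<b^{n+j+1}$. There are $\gg_b(b-1)^{n+j}$ integers up to $x$ without the digit $a$. All but at most $3(b-1)^n$ of them lie in disjoint sets of the form \eqref{block}, of type (M) and with $h<b^{j+1}$, which are contained in $[1,x]$ and consist of integers without the digit $a$. So the lower limit in the corollary is at least $c-O_b((b-1)^{-j})$. Letting $j\to\infty$ completes the proof.

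\end{document}
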